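\documentclass[reqno]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\mni}{\medskip\noindent}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\ol}{\overline}
\newcommand{\SL}{\mathbf{SL}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Div}{div}

\title{Steenrod operations and torsors for groups of type $E_8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Rost invariant of a torsor for a simple, simply connected group is a Galois cohomology class of degree $3$. Serre's ``Conjecture II'' concerns the fields over which all such classes vanish. Over an arbitrary field one can ask whether this class is the only obstruction to triviality. We prove that it is, up to extensions of degree prime to $5$, for every group of type $E_8$. Thus the Rost invariant classifies groups of type $E_8$ at the prime $5$. Together with the theorem of Merkurjev--Suslin, this shows that for every prime $p\geq 5$ the Rost invariant is the only obstruction to a point of degree prime to $p$, except in type $A$ with index divisible by $p^2$. The proof applies Steenrod operations to a trivialization of the Rost invariant to produce a zero-cycle on the torsor, and computes its degree by a fixed point formula.
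\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Statement of Results} \label{sec-int}

\mni
Let $K$ be a field, and let $G$ be an absolutely simple, simply connected algebraic group over $K$. Serre's ``Conjecture II'' asserts that all $G$-torsors are trivial when $K$ is perfect of cohomological dimension $\leq 2$, \cite{SerrePP}. Bayer-Fluckiger and Parimala proved this for the classical groups, \cite{BP}. In type $E_8$ it is known only for special classes of fields. Among them are the function fields of surfaces over algebraically closed fields, \cite{dJHS}, and the function fields of curves over the pseudo algebraically closed fields treated by Starr, \cite{Starr}.

\mni
Over a general field there is a first obstruction. Every $G$-torsor $E$ has a \emph{Rost invariant},
$$
r_G(E)\in H^3(K,\QQ/\ZZ(2)),
$$
which vanishes if $E$ is trivial, \cite{GMS}. Denote its $p$-primary component by $r_G(E)_p$. This component vanishes if $E$ has a closed point of degree prime to $p$. The converse is a form of ``Conjecture II'', at the prime $p$, with no hypothesis on the field. Merkurjev and Suslin proved the converse for $\SL_1(A)$ when $A$ has index $p$, \cite[Theorem 12.2]{MS}. Rost proved it for type $F_4$ and $p=3$ by means of a chain lemma for Albert algebras, \cite{RostAlbert}. In type $E_8$, Chernousov proved it for $p=5$ when $G$ is \emph{split}, \cite{Chernousov}. For related results on split and quasi-split groups, see \cite{GarLow} and \cite{Semenov}.

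\mni
Torsors do not form a group. So Chernousov's theorem recognizes the split group of type $E_8$, but it does not compare two anisotropic groups with each other. Our main theorem holds for every group of this type.

\begin{thm} \label{thm-main}
For every field $K$, for every group $G$ of type $E_8$ over $K$, a $G$-torsor $E$ has a closed point of degree prime to $5$ if and only if $r_G(E)_5$ is zero.
\end{thm}

\mni
Denote by $G_0$ the split group of type $E_8$. It is its own automorphism group, so $H^1(K,G_0)$ is the set of isomorphism classes of groups of type $E_8$ over $K$. For such a group $G$, denote by $r(G)$ the Rost invariant of its class. A field is \emph{$p$-special} if the degree of every finite extension is a power of $p$.

\begin{thm} \label{thm-class}
Two groups $G$ and $G'$ of type $E_8$ over a field $K$ become isomorphic over a finite extension of degree prime to $5$ if and only if $r(G)_5$ equals $r(G')_5$.

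If $K$ is $5$-special of characteristic $0$, then $G\mapsto r(G)$ is a bijection from the isomorphism classes of groups of type $E_8$ to the symbols in $H^3(K,\ZZ/5\ZZ)$. In that case, for every nonsplit $G$ there are exactly four groups of type $E_8$ that are split by the same $5$-special extension fields as $G$.
\end{thm}

\mni
The description of the image was known, \cite{GarMem}, \cite[Section 8]{GarSurvey}; the new assertion is injectivity. For primes $p\geq 5$, the nonsplit groups of type $E_8$ were the only missing case of the following statement.

\begin{thm} \label{thm-all}
Let $K$ be a field, let $p\geq 5$ be a prime, and let $G$ be an absolutely simple, simply connected group over $K$. If $G$ is $\SL_1(A)$ or $\mathbf{SU}(A,\tau)$, assume that $p^2$ does not divide the index of $A$. Then a $G$-torsor $E$ has a closed point of degree prime to $p$ if and only if $r_G(E)_p$ is zero.
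\end{thm}

\mni
The statement fails for $p=2$, for $p=3$, and for index $p^2$; standard examples are recalled in Section \ref{sec-sharp}. We do not remove the extension of degree prime to $p$. In particular, these theorems do not settle ``Conjecture II'' itself.

\mni
The proof of Theorem \ref{thm-main} gives a formula for the required zero-cycle. In characteristic $0$, a torsor $E$ with trivial Rost invariant carries a motivic cohomology class $y\in H^{3,2}(E,\ZZ)$. With $\beta$ and $P^i$ the Bockstein and the reduced powers modulo $5$, set
$$
x=\beta P^1 y\in \CH^6(E)/5, \qquad z=x^{24}\cdot (P^5x)^4\in \CH^{248}(E)/5.
$$
The dimension of $E$ is $248$, so $z$ is the class of a zero-cycle. If $r(G)_5$ is nonzero, we show that $z$ has a well-defined degree modulo $5$, and that this degree is $-1$.

\mni
Several of the ideas have precedents. The use of Milnor operations to pass from Galois cohomology to algebraic cycles is due to Voevodsky, \cite{VoeBK}. Rost computed a characteristic number of $\SL_1(A)$-torsors from the fixed points of $(\ZZ/p\ZZ)^2$, \cite[Section 3]{RostICM}. Karpenko and Merkurjev determined the Chow groups of $\SL_1(A)$ in prime degree, where the powers of a class of codimension $p+1$ play the role of our cycles, \cite{KM}. Pirutka and Yagita used Steenrod operations on the subgroup $(\ZZ/5\ZZ)^3$ of $E_8$ to detect non-algebraic classes, \cite{PY}.

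%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Rost Invariant} \label{sec-Rost}

\mni
In Sections \ref{sec-Rost}--\ref{sec-fixed} all fields have characteristic $0$. For a smooth, integral variety $X$ over $K$, denote by $A^1(X,K_2)$ the middle cohomology of the Gersten complex,
$$
K_2(K(X)) \to \bigoplus_{v\in X^{(1)}} K(v)^\times \xrightarrow{\ \Div\ } \bigoplus_{v\in X^{(2)}} \ZZ.
$$
This is the motivic cohomology group $H^{3,2}(X,\ZZ)$. By the work of Merkurjev and Suslin, \cite{Suslin}, the \'etale cycle class gives an injection,
\begin{equation} \label{eq-inj}
A^1(X,K_2)/5 \hookrightarrow H^3_{\text{\'et}}(X,\mu_5^{\otimes 2}).
\end{equation}

\begin{thm}[Rost; see {\cite[Part II, Sections 6--9]{GMS}}] \label{thm-Rost}
Let $G$ be absolutely simple and simply connected over $K$, and let $E$ be a $G$-torsor.
\begin{enumerate}
\item[(i)] The group $A^1(G,K_2)$ is infinite cyclic, and it is unchanged by extension of the base field.
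\item[(ii)] If $r_G(E)$ is zero, then $A^1(E,K_2)\to A^1(E_{\ol{K}},K_2)\cong \ZZ$ is bijective.
\item[(iii)] The kernel of $H^3(K,\QQ/\ZZ(2))\to H^3(K(E),\QQ/\ZZ(2))$ is generated by $r_G(E)$.
\end{enumerate}
\end{thm}

\mni
Now let $G$ have type $E_8$. Every $G$-torsor is $\Isom(G,G')$ for a group $G'$ of type $E_8$. The Rost invariant is compatible with twisting,
\begin{equation} \label{eq-twist}
r_G(\Isom(G,G')) = r(G')-r(G).
\end{equation}
This formula holds in every characteristic, \cite[Lemme 7]{Gille}.

\begin{thm}[\cite{Chernousov}, \cite{GarMem}] \label{thm-Ch}
Over a $5$-special field, every group $G$ of type $E_8$ with $r(G)=0$ is split.
\end{thm}

\begin{lem} \label{lem-iso}
If a group $G$ of type $E_8$ has a proper parabolic subgroup, then $r(G)_5$ is zero.
\end{lem}

\begin{proof}
By the tables of \cite{TitsClass}, the semisimple anisotropic kernel of $G$ is trivial or has type $D_4$, $D_6$, $D_7$, $E_6$, or $E_7$. Every group of one of these types is split by an extension of degree $2^a3^b$, \cite{TitsDeg}. Such an extension splits $G$, and so $2^a3^b\, r(G)$ is zero.
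\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Zero-Cycles on Torsors} \label{sec-cycles}

\mni
Denote $\CH^n(X)/5$ by $\Ch^n(X)$. For smooth $X$ this equals $H^{2n,n}(X,\FF_5)$. Voevodsky constructed additive operations on motivic cohomology with coefficients in $\FF_5$,
$$
\beta:H^{a,b}\to H^{a+1,b}, \qquad P^i:H^{a,b}\to H^{a+8i,b+4i},
$$
that commute with pullback and with extension of the base field, \cite{VoeOps}. Over $\CC$, the map to singular cohomology takes them to the classical operations of the same names, \cite[Section 3.4]{VoeEM}.

\begin{defn} \label{defn-z}
For a smooth variety $X$ and for $y\in A^1(X,K_2)$, with reduction $\ol{y}$ in $H^{3,2}(X,\FF_5)$, define
$$
x(y)=\beta P^1\ol{y}\in \Ch^6(X), \qquad z(y)=x(y)^{24}\cdot\big(P^5x(y)\big)^4\in \Ch^{248}(X).
$$
The same formulas define $x(y)$ and $z(y)$ for a singular cohomology class $y$ of degree $3$.
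\end{defn}

\mni
Here $P^5x(y)$ has codimension $26$, and $6\cdot 24+26\cdot 4$ equals $248$. For every integer $n$ we have $z(ny)=n^{28}z(y)$. Since $4$ divides $28$,
\begin{equation} \label{eq-scale}
z(ny)=z(y) \ \text{ if } 5\nmid n, \qquad z(ny)=0 \ \text{ if } 5\mid n.
\end{equation}

\mni
Torsors are affine, so degrees of zero-cycles require a compactification. The group $G_0$ is adjoint. Denote by $W$ its wonderful compactification over $\QQ$, \cite{DP}. This is a smooth, projective $(G_0\times G_0)$-variety whose open orbit is $G_0$. Each of the other orbits has an equivariant morphism to a product $(G_0/P)\times (G_0/P^-)$, with $P$ and $P^-$ opposite proper parabolic subgroups.

\mni
Let $E$ be $\Isom(G,G')$. Twisting $W$ by the classes of $G'$ and $G$ gives a smooth, projective compactification $\ol{E}$ of $E$. When $G'$ equals $G$, denote this by $\ol{G}$; it is the twist of $W$ for the conjugation action of $G_0$. Over every field where $E$ has a point, the pairs $(\ol{E},E)$ and $(\ol{G},G)$ are isomorphic.

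\begin{lem} \label{lem-deg}
If $r(G)_5$ is nonzero, then the degree of zero-cycles induces a homomorphism,
$$
\deg:\Ch^{248}(E)\to \FF_5.
$$
It is compatible with every field extension over which $r(G)_5$ remains nonzero.
\end{lem}

\begin{proof}
Let $v$ be a closed point of $\ol{E}\setminus E$. By the description of the orbits, $G$ has a proper parabolic subgroup over $K(v)$. By Lemma \ref{lem-iso}, $r(G)_5$ vanishes over $K(v)$. By restriction and corestriction, $5$ divides $[K(v):K]$. Thus the degree map on $\Ch^{248}(\ol{E})$ vanishes on cycles supported in the boundary. By the localization sequence it factors through $\Ch^{248}(E)$. The degree map on $\ol{E}$ is compatible with all field extensions, which gives the last assertion.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A Universal Family} \label{sec-univ}

\mni
Choose a linear representation of $G_0$ over $\QQ$ and an invariant open subset $U$, with complement of codimension $\geq 250$, such that $U\to B=U/G_0$ is a torsor over a smooth, quasi-projective variety, \cite[Remark 1.4]{Totaro}. With $G_0$ acting by conjugation on $G_0$ and on $W$, form
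$$
\mc{G}=(U\times G_0)/G_0\ \subset\ \mc{W}=(U\times W)/G_0.
$$
Then $\pi:\mc{G}\to B$ is a group scheme of type $E_8$, with identity section $e$, and $\mc{W}\to B$ is smooth and projective. For every group $G$ of type $E_8$ over a field $L$, the pair $(\ol{G},G)$ is the fiber of $(\mc{W},\mc{G})$ over an $L$-point of $B$. Indeed, by Hilbert's Theorem 90 the corresponding twist of $U$ is a dense open subset of an $L$-vector space, and so it has an $L$-point.

\begin{lem} \label{lem-univ}
There exists a class $Y\in A^1(\mc{G},K_2)$ with $e^*Y=0$ whose restriction to the generic fiber of $\pi$ is a generator.
\end{lem}

\begin{proof}
Represent a generator on the generic fiber by a Gersten cocycle $\alpha$, and consider $\alpha$ as a cochain on $\mc{G}$. No component of the codimension $2$ cycle $\Div(\alpha)$ dominates $B$. Since $\pi$ is smooth with geometrically integral fibers, the generic point of each component is either a codimension $1$ point of a fiber $\mc{G}_b$ with $b\in B^{(1)}$, or the generic point of a fiber $\mc{G}_b$ with $b\in B^{(2)}$.

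\mni
Every fiber is semisimple and simply connected, so its Picard group is zero. Thus we can remove the components of the first kind by subtracting from $\alpha$ rational functions on finitely many fibers $\mc{G}_b$ with $b\in B^{(1)}$. After this, $\Div(\alpha)$ equals $\pi^*Z$ for a codimension $2$ cycle $Z$ on $B$. The class of $\pi^*Z$ in $\CH^2(\mc{G})$ is zero. Pulling back by $e$, the class of $Z$ in $\CH^2(B)$ is zero as well. Write $Z=\Div(\alpha_0)$.

\mni
Now $\alpha-\pi^*\alpha_0$ is a cocycle, and its restriction to the generic fiber has not changed. Denote its class by $Y'$, and set $Y=Y'-\pi^*e^*Y'$. The second term is zero on the generic fiber, since $A^1(-,K_2)$ vanishes on the spectrum of a field.
\end{proof}

\begin{defn} \label{defn-d}
Fix such a class $Y$. Fix a class $\ol{z}\in\Ch^{248}(\mc{W})$ that restricts to $z(Y)$ on $\mc{G}$. Define $d\in \FF_5=\Ch^0(B)$ to be the pushforward of $\ol{z}$.
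\end{defn}

\begin{prop} \label{prop-const}
For every field $L$ and every group $G$ of type $E_8$ over $L$ with $r(G)_5\neq 0$, there exists $y\in A^1(G,K_2)$ with $\deg z(y)=d$.
\end{prop}

\begin{proof}
Realize $(\ol{G},G)$ as a fiber of $(\mc{W},\mc{G})$, and let $y$ be the restriction of $Y$. Since $\mc{W}\to B$ is smooth and proper, the restriction of $\ol{z}$ to $\ol{G}$ has degree $d$. Its further restriction to $G$ is $z(y)$. Now apply Lemma \ref{lem-deg}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A Fixed Point Computation} \label{sec-fixed}

\mni
The number $d$ can be computed over $\CC$. In this section $G_0$, $W$, and $U$ denote the spaces of complex points.

\mni
We use the following facts about the Jordan subgroup of order $5^3$, \cite{Alek}, \cite{Griess}, \cite[Section 8]{AGMV}. The group $G_0$ has a subgroup $H=(\SL_5\times\SL_5)/\mu_5$ of maximal rank. Each factor $\SL_5$ embeds in $G_0$ and is generated by root subgroups. So the restriction map $H^3(G_0,\ZZ)\to H^3(\SL_5,\ZZ)$ is an isomorphism of infinite cyclic groups. There is a subgroup $\Gamma\cong(\ZZ/5\ZZ)^3$ of $H$ with these properties.
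\begin{enumerate}
\item[(a)] It contains the center $Z(H)\cong\ZZ/5\ZZ$. Each projection $H\to\mathbf{PGL}_5$ maps $\Gamma/Z(H)$ isomorphically to the group generated by the cyclic permutation matrix and $\text{diag}(1,\zeta,\dots,\zeta^4)$, where $\zeta=e^{2\pi i/5}$.
\item[(b)] It equals its centralizer in $G_0$.
\item[(c)] Its normalizer acts on it through $\SL_3(\FF_5)$.
\end{enumerate}

\mni
Choose a basis $u_1,u_2,u_3$ of $H^1(B\Gamma,\FF_5)$, and set $t_i=\beta u_i$. Then $H^*(B\Gamma,\FF_5)$ is the tensor product of the exterior algebra on the $u_i$ and the polynomial ring on the $t_i$. The group $H^3(B\Gamma,\ZZ)$ is an $\FF_5$-vector space that reduces isomorphically onto the span of the classes $\beta(u_iu_j)$. Denote by $t$, resp.\ $t^{[q]}$, the column vector with entries $t_i$, resp.\ $t_i^q$. The Moore determinant,
$$
M=\det\big(t,t^{[5]},t^{[25]}\big),
$$
is a product of $31$ linear forms in the $t_i$, one from each line of nonzero $\FF_5$-linear forms.

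\mni
If $\Gamma$ acts holomorphically on a compact complex manifold $X$ with finitely many fixed points, then for every $a\in H^*_\Gamma(X,\FF_5)$,
\begin{equation} \label{eq-loc}
\int_X a=\sum_{c\in X^\Gamma}\frac{a|_c}{\text{eu}(T_cX)} \quad \text{in } H^*(B\Gamma,\FF_5)[1/M].
\end{equation}
Here $\text{eu}$ is the equivariant Euler class. This follows from the localization theorem, \cite[Section 4]{Quillen}, by the argument of \cite[Section 3]{AB}.

\begin{lem} \label{lem-fixed}
For the conjugation action, the fixed points of $\Gamma$ on $W$ are the $125$ points of $\Gamma\subset G_0$. At each of them the Euler class of the tangent space equals $M^8$.
\end{lem}

\begin{proof}
If $\Gamma$ fixed a boundary point, then it would lie in a proper parabolic subgroup. Being finite, it would lie in a Levi subgroup, and so it would centralize a nontrivial torus. This contradicts (b). Also by (b), the fixed points in $G_0$ are the points of $\Gamma$.

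\mni
At each fixed point, translation identifies the tangent representation with the Lie algebra. As a representation of $H$, this is the sum of $\mf{sl}_5\oplus\mf{sl}_5$ and four summands of dimension $50$. These have the form $\bigwedge^j\CC^5\otimes\bigwedge^{j'}\CC^5$ for $j=1,\dots,4$. A nontrivial element of $Z(H)$ has trace $48-50=-2$. For an element of $\Gamma\setminus Z(H)$, both components have characteristic polynomial $T^5-1$, by (a). So this element has trace $-1$ on each copy of $\mf{sl}_5$, and it has trace $0$ on the other summands.

\mni
Thus every nontrivial element of $\Gamma$ has trace $-2$. It follows that each of the $124$ nontrivial characters occurs exactly twice. The product of all nonzero linear forms is $\pm M^4$, so the Euler class is $M^8$.
\end{proof}

\mni
The space $G_0$ is $2$-connected, and $\Gamma$ fixes the identity. Thus, with coefficients in $\ZZ$ or in $\FF_5$, there is a short exact sequence,
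\begin{equation} \label{eq-split}
0\to H^3(B\Gamma)\to H^3_\Gamma(G_0)\to H^3(G_0)\to 0,
\end{equation}
split by restriction to the identity. Fix a generator of $H^3(G_0,\ZZ)$. Let $\eta\in H^3_\Gamma(G_0,\ZZ)$ be its unique lift that vanishes at the identity.

\begin{lem} \label{lem-bij}
The map $\Gamma\to H^3(B\Gamma,\ZZ)$, $c\mapsto \eta|_c$, is a bijection.
\end{lem}

\begin{proof}
By uniqueness, the normalizer of $\Gamma$ preserves $\eta$. So the map is equivariant for $\SL_3(\FF_5)$. This group is transitive on the $124$ nonzero elements of the source, and also on the $124$ nonzero elements of the target. Thus it suffices to prove that $\eta|_c$ is nonzero for one $c$. Take $c$ to be the scalar matrix $\zeta^{-1}$ in the first factor $\SL_5$.

\mni
For a line $\ell\in\PP^4$, denote by $\text{pr}_\ell$ the orthogonal projection of $\CC^5$ onto $\ell$. The map
$$
[0,1]\times\PP^4\to \SL_5, \qquad (s,\ell)\mapsto e^{-2\pi is/5}\big(1+(e^{2\pi is}-1)\,\text{pr}_\ell\big),
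$$
is constant with value $1$ for $s=0$, and it is constant with value $c$ for $s=1$. So it defines a map $\phi$ on the unreduced suspension $\Sigma\PP^4$. The matrices in (a) are unitary, so $\phi$ is $\Gamma$-equivariant. Modulo scalars, $\phi$ is the reflection map that gives the cells of the unitary group. In particular, its restriction to $\Sigma\PP^1=S^3$ generates $\pi_3(\SL_5)$. Hence $\phi^*\eta$ lifts a generator of $H^3(\Sigma\PP^4,\ZZ)$.

\mni
Suppose that $\eta|_c$ is zero. Then $\phi^*\eta$ vanishes at both poles. By the Mayer--Vietoris sequence, it is the boundary of a class $h\in H^2_\Gamma(\PP^4,\ZZ)$, and $h$ lifts a generator of $H^2(\PP^4,\ZZ)$. Thus $\int_{\PP^4}h^4$ equals $1$. By (a), the group $\Gamma$ has no fixed point on $\PP^4$. So this integral is zero modulo $5$ by \eqref{eq-loc}, a contradiction.
\end{proof}

\begin{lem} \label{lem-sum}
The sum of $z(y)$ over all $y\in H^3(B\Gamma,\ZZ)$ equals $-M^8$.
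\end{lem}

\begin{proof}
The reductions of these classes are
$$
y_a=a_1\beta(u_2u_3)+a_2\beta(u_3u_1)+a_3\beta(u_1u_2), \qquad a=(a_1,a_2,a_3)\in\FF_5^3.
$$
The total reduced power is multiplicative, it fixes $u_i$, and it sends $t_i$ to $t_i+t_i^5$. From $\beta(u_iu_j)=t_iu_j-u_it_j$ we obtain
$$
\beta P^1\beta(u_iu_j)=t_i^5t_j-t_it_j^5, \qquad P^5(t_i^5t_j-t_it_j^5)=t_i^{25}t_j-t_it_j^{25}.
$$
Using also $a_i^5=a_i$, this gives
\begin{align*}
x(y_a)&=-\det\big(a,t,t^{[5]}\big),\\
P^5x(y_a)&=-\det\big(a,t,t^{[25]}\big),\\
x(y_a)^5&=-\det\big(a,t^{[5]},t^{[25]}\big).
\end{align*}
Denote these three linear forms in $a$ by $\ell_1,\ell_2,\ell_3$. Then $z(y_a)$ equals $(\ell_1\ell_2\ell_3)^4$. Up to signs and order, the $\ell_i$ are the rows of the adjugate of the matrix $(t,t^{[5]},t^{[25]})$. So their determinant is $\pm M^2$.

\mni
The sum of $b^n$ over $b\in\FF_5$ is $-1$ if $n$ is a positive multiple of $4$, and otherwise it is $0$. So the sum over $\FF_5^3$ of a form of degree $12$ is the negative of its coefficient of $(a_1a_2a_3)^4$. Over the field $\FF_5(t_1,t_2,t_3)$, the group $\mathbf{GL}_3$ preserves the ideal $(a_1^5,a_2^5,a_3^5)$. The degree $12$ part of the quotient ring is one-dimensional, spanned by $(a_1a_2a_3)^4$. So $\mathbf{GL}_3$ acts on it by $\det^4$. Therefore the coefficient of $(a_1a_2a_3)^4$ in $(\ell_1\ell_2\ell_3)^4$ is $(\pm M^2)^4=M^8$.
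\end{proof}

\begin{prop} \label{prop-d}
The number $d$ equals $-1$.
\end{prop}

\begin{proof}
Pull back $Y$ and $\ol{z}$ along $U/\Gamma\to B$, and take their classes in singular cohomology with coefficients in $\FF_5$. The space $U$ is $498$-connected, so these are equivariant classes,
$$
Y_\Gamma\in H^3_\Gamma(G_0,\FF_5), \qquad \ol{z}_\Gamma\in H^{496}_\Gamma(W,\FF_5).
$$
The integral of $\ol{z}_\Gamma$ over $W$ is $d$. The restriction of $\ol{z}_\Gamma$ to $G_0$ is $z(Y_\Gamma)$.

\mni
By Theorem \ref{thm-Rost}(i) and \eqref{eq-inj}, the \'etale class of $Y$ is nonzero on the geometric generic fiber of $\pi$. Since $\pi$ is \'etale locally a product and $B$ is connected, this class is nonzero on every geometric fiber. Also $e^*Y$ is zero. Thus, by \eqref{eq-split}, $Y_\Gamma$ is the reduction of $n\eta$ for an integer $n$ prime to $5$. By \eqref{eq-scale}, $z(Y_\Gamma)$ equals $z(\eta)$. Now \eqref{eq-loc} and Lemmas \ref{lem-fixed}, \ref{lem-bij}, and \ref{lem-sum} give
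\[
d=\sum_{c\in\Gamma}\frac{z(\eta|_c)}{M^8}=\frac{-M^8}{M^8}=-1. \qedhere
\]
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Specialization to Positive Characteristic} \label{sec-charp}

\mni
As in \cite[Section 6]{Starr}, we pass from characteristic $0$ to positive characteristic by the Grothendieck--Serre conjecture for DVRs. Let $K$ have positive characteristic. Let $R$ be a complete DVR with residue field $K$ whose fraction field $F$ has characteristic $0$, e.g., a Cohen ring. Every torsor over $K$ for a smooth, affine $R$-group scheme lifts to $R$. In particular, semisimple groups and their torsors lift.

\begin{lem} \label{lem-spec}
Let $\mc{E}$ be a torsor for a semisimple group scheme over $R$, and let $p$ be a prime. If $\mc{E}_F$ has a closed point of degree prime to $p$, then so does $\mc{E}_K$.
\end{lem}

\begin{proof}
Let $F'$ be the residue field of such a point. The integral closure $R'$ of $R$ in $F'$ is a complete DVR, and the degree of its residue field over $K$ divides $[F':F]$. The torsor is trivial over $F'$, so it is trivial over $R'$, \cite{Nisnevich}, \cite{Guo}. Hence it is trivial over the residue field of $R'$.
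\end{proof}

\mni
We also need the following comparison, which includes characteristic $5$.

\begin{thm}[{\cite[Th\'eor\`eme 2]{Gille}}] \label{thm-lift}
There is a homomorphism
$$
H^3(K,\QQ/\ZZ(2))\to H^3(F,\QQ/\ZZ(2))
$$
that, for every $G_0$-torsor over $R$, sends the Rost invariant of the closed fiber to the Rost invariant of the generic fiber.
\end{thm}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proofs of Theorems \ref{thm-main}, \ref{thm-class}, \ref{thm-all}} \label{sec-proofs}

\mni
In each theorem the condition on the Rost invariant is necessary, by restriction and corestriction. We prove that it is sufficient.

\mni
\textbf{Theorem \ref{thm-main} in Characteristic $0$.}
Replace $K$ by the fixed field of a Sylow $5$-subgroup of its absolute Galois group. A point over this field is defined over a finite extension of degree prime to $5$. Thus assume that $K$ is $5$-special. Then all cohomology classes of positive degree are $5$-primary, and the hypothesis is that $r_G(E)$ is zero. Write $E=\Isom(G,G')$.

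\mni
If $r(G)$ is zero, then so is $r(G')$, by \eqref{eq-twist}. By Theorem \ref{thm-Ch} both groups are split, and $E$ is trivial. So assume that $r(G)$ is nonzero.

\mni
By Theorem \ref{thm-Rost}(ii), there is a class $y_E\in A^1(E,K_2)$ that is a generator over $\ol{K}$. By Lemma \ref{lem-deg}, the zero-cycle class $z(y_E)$ has a degree in $\FF_5$. We compute this degree over the function field $L=K(E)$. This is allowed because $r(G)$ remains nonzero over $L$, by Theorem \ref{thm-Rost}(iii).

\mni
The generic point of $E$ identifies $(\ol{E}_L,E_L)$ with $(\ol{G}_L,G_L)$. By Theorem \ref{thm-Rost}(i), it takes $y_E$ to a generator $y_G$ of $A^1(G_L,K_2)$. By Propositions \ref{prop-const} and \ref{prop-d}, there is an integer $n$ with $\deg z(ny_G)=-1$. By \eqref{eq-scale}, $n$ is prime to $5$, and
$$
\deg z(y_E)=\deg z(y_G)=-1.
$$
Therefore $E$ has a closed point of degree prime to $5$.

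\mni
\textbf{Theorem \ref{thm-main} in Positive Characteristic.}
Write $E=\Isom(G,G')$, and lift $G$ and $G'$ to a ring $R$ as in Section \ref{sec-charp}. Let $\mc{E}$ be the torsor of isomorphisms between the lifts. By \eqref{eq-twist} and Theorem \ref{thm-lift}, the $5$-primary component of the Rost invariant of $\mc{E}_F$ is zero. By the previous case, $\mc{E}_F$ has a closed point of degree prime to $5$. By Lemma \ref{lem-spec}, so does $E$.

\mni
\textbf{Theorem \ref{thm-class}.}
The first assertion is Theorem \ref{thm-main} for $\Isom(G,G')$, together with \eqref{eq-twist}. Now let $K$ be $5$-special of characteristic $0$. Then the first assertion says that $G\mapsto r(G)$ is injective. The map $H^1(K,\Gamma)\to H^1(K,G_0)$ is surjective, and its composition with the Rost invariant is a nonzero multiple of the cup product of the three coordinates, \cite{GarMem}, \cite[Section 8]{GarSurvey}. So the image is the set of symbols.

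\mni
By Theorem \ref{thm-Ch}, a $5$-special extension field splits $G$ if and only if it kills $r(G)$. For $G$ nonsplit, the four nonzero multiples of $r(G)$ are symbols. So they give four groups with the same $5$-special splitting fields. Conversely, let $G'$ have the same $5$-special splitting fields as $G$. Then $r(G')$ is nonzero. It vanishes over a $5$-special closure of the function field of $\Isom(G_0,G)$, and hence over that function field. By Theorem \ref{thm-Rost}(iii), it is a multiple of $r(G)$.

\mni
\textbf{Theorem \ref{thm-all}.}
If $G$ has type $E_8$ and $p$ equals $5$, this is Theorem \ref{thm-main}.

\mni
Let $G$ have type $A$. After an extension of degree prime to $p$, the group is $\SL_1(A)$ with $A$ of index $1$ or $p$. The torsor is $\{\Nrd=\lambda\}$ for some $\lambda\in K^\times$. Its Rost invariant generates the same subgroup as $(\lambda)\cup[A]$, \cite[Part II, Section 11]{GMS}. If this class is zero, then $\lambda$ is a reduced norm, by \cite[Theorem 12.2]{MS} and, in characteristic $p$, by \cite{Gille}.

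\mni
In all other cases $p$ is not a torsion prime for the type of $G$. In characteristic $0$, both $G$ and $E$ are then split by an extension of degree prime to $p$, \cite{TitsDeg}, \cite[Section 2]{SerrePP}. Lemma \ref{lem-spec} extends the conclusion to positive characteristic. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Hypotheses of Theorem \ref{thm-all}} \label{sec-sharp}

\mni
Each of the following well-known torsors has trivial Rost invariant, but has no closed point of degree prime to $p$. The field $k$ has characteristic $0$.

\mni
\textbf{The Prime $2$.}
The compact real group of type $E_8$ has trivial Rost invariant, \cite[Section 8]{GarSurvey}. It defines a nontrivial $G_0$-torsor over $\mathbb{R}$.

\mni
\textbf{The Prime $3$.}
Let $N$ be the cubic norm of an Albert division algebra over $k$. Its isometry group is simply connected of type $E_6$, with trivial Tits class. Over $k(\!(s)\!)$, the form $sN$ defines a torsor that comes from the center. So its Rost invariant is zero, \cite{GQ}. Over every extension of degree prime to $3$, the nonzero values of $N$ have valuation divisible by $3$, whereas $s$ does not. Thus $N$ and $sN$ remain non-isometric.

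\mni
\textbf{Index $p^2$.}
Let $A$ be a division algebra over $k$ of degree $p^2$ and period $p$. Over $k(\!(s)\!)$, the class $(s^p)\cup[A]$ is zero. Over every extension of degree prime to $p$, the nonzero reduced norms have valuation divisible by $p^2$. Thus $s^p$ is not a reduced norm.

\end{document}
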